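\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Singular anti-self-dual instantons and zeros of harmonic spinors on Cayley submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider a closed $8$-manifold $M$ carrying an almost $Spin(7)$-structure $\Omega$, not necessarily torsion-free. The map $\varphi\mapsto *(\Omega\wedge\varphi)$ on $2$-forms has eigenvalues $3$ and $-1$. We write $P_+$ for the projection onto the first eigenspace $\Lambda^2_+$, which has rank $7$. A connection $A$ is called an $\Omega$-anti-self-dual instanton if
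\[P_+F_A=0.\]

This equation is central to the programme of S. K. Donaldson and R. P. Thomas \cite{DT}. G. Tian \cite{Ti} showed that the energy of a sequence of solutions concentrates along a Cayley cycle. In the opposite direction, S. Brendle \cite{Br} started from a Cayley submanifold $S$ whose normal bundle admits an $SU(2)$-structure, and placed a basic instanton of scale $\eps\lambda$ in each normal space, with $\inf\lambda\geq1$. Assuming $H^2_+(M)=0$, he reduced the existence of a nearby solution to a balancing condition on $S$. Its leading term is an instance of the Fueter equation \cite{DS,Ha}. T. Walpuski \cite{Wa} then proved, for torsion-free $\Omega$, that an unobstructed background instanton, Cayley submanifold and Fueter section can be glued to smooth instantons. His theorem allows general structure groups and charges. In both papers the scale of the bubble is bounded away from zero along $S$.

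For $SU(2)$-instantons of charge one, this is a topological restriction. Let $S\subset M$ be a closed Cayley submanifold with a spin structure, and let $B$ be an instanton on a quaternionic line bundle $E_0$ over $M$. There are quaternionic line bundles $\Sigma^+,\Sigma^-,U$ over $S$, the first two being the spinor bundles, such that
\[TS=\Hom_\HH(\Sigma^+,\Sigma^-),\qquad NS=\Hom_\HH(\Sigma^+,U).\]
Put $W=\Hom_\HH(\Sigma^+,E_0|_S)$. Sections of $NS$ and of $W$ are acted on by the Dirac operator
\[Du=\sum_i(\nabla_{e_i}u)\,e_i^*,\]
where $(e_i)$ is an orthonormal frame of $TS$. If $\Omega$ is torsion-free, $\nabla$ is induced by $B$ and the Levi-Civita connection. In general there is a torsion correction, given in Lemma 3.1. On $NS$, the operator $D$ is the linearized Cayley equation \cite{Mc}. The scale and framing of the bubbles are described by a section $\psi_0$ of $W$, the scale being $|\psi_0|$, and the Fueter equation reads $D\psi_0=0$. Now $W$ has rank $4$ and Euler number
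\[c_2(E_0)[S]+\tfrac14\big(2\chi(S)+3\sigma(S)\big).\]
So $\psi_0$ must vanish somewhere unless this number is zero, and transverse zeros persist under perturbation in any case. Neither \cite{Br} nor \cite{Wa} applies when there are zeros.

In this paper we carry out the gluing for spinors with arbitrary transverse zeros, and determine the singularities that these zeros produce. The action of $\mathfrak{sp}(\Sigma^+)$ orients $TS$ and $W$. We call a zero $p$ \emph{positive} or \emph{negative} according to the sign of $\det\nabla\psi_0(p)$. Convergence of connections is understood up to gauge, and the basic instanton has energy $8\pi^2$.

\begin{theorem}
Suppose that $P_+d_B$ is surjective, and that $D$ is surjective on $NS$ and on $W$. Let $\psi_0$ be a solution of $D\psi_0=0$ which is transverse to the zero section of $W$, with zeros $p_1,\dots,p_m$. Then for every small $\eps>0$ there are points $p_j^\eps\in M$ with $\dist(p_j^\eps,p_j)\leq C\eps$, and a smooth $\Omega$-anti-self-dual $SU(2)$-instanton $A_\eps$ of finite energy over $M\setminus\{p_1^\eps,\dots,p_m^\eps\}$, with the following properties.

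(i) As $\eps\to0$, $A_\eps$ converges to $B$ on $M\setminus S$, and $|F_{A_\eps}|^2\to|F_B|^2+8\pi^2\mathcal H^4|_S$ as measures. After dilation by $\eps^{-1}$ about a point $x\in S$ with $\psi_0(x)\neq0$, $A_\eps$ converges to the pull-back of the basic instanton of scale $|\psi_0(x)|$ on $N_xS$.

(ii) If $p_j$ is positive, then for small $r$
\[C^{-1}\eps^{-2}\leq r^2\max_{\partial B_r(p_j^\eps)}|F_{A_\eps}|\leq C\eps^{-2}.\]
For fixed $\eps$, the blow-ups of $A_\eps$ at $p_j^\eps$ converge to the pull-back of a charge one instanton on $S^4$ under a Hopf map $\R^8\setminus\{0\}\to S^4$.

(iii) If $p_j$ is negative, then for small $r$
\[C^{-1}(\eps^{-2}+|\log r|)\leq r^2\max_{\partial B_r(p_j^\eps)}|F_{A_\eps}|\leq C(\eps^{-2}+|\log r|).\]
For fixed $\eps$, the blow-ups of $A_\eps$ at $p_j^\eps$ converge to a flat connection away from a Cayley plane, and their energy densities converge to $8\pi^2\mathcal H^4$ on that plane.
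\end{theorem}

For trivial $B$, the first hypothesis is Brendle's condition $H^2_+(M)=0$. For $m=0$ and torsion-free $\Omega$, the existence statement is contained in \cite{Wa}. The new case is $m>0$.

Zeros of Fueter maps have been studied in the holomorphic setting. Y. Li \cite{Li1,Li2} used a monad ansatz to build local Hermitian Yang-Mills connections in $\mathbb C^3$ which are singular at such zeros, and our use of the ADHM construction is in the same spirit. His existence proofs rest on the Dirichlet problem for Hermitian metrics, which has no analogue here. For tangent cones of Hermitian Yang-Mills connections see X. Chen and S. Sun \cite{CS}; flat tangent cones with a multiplicity one blow-up line occur in \cite{Ch}. The cones in (ii) form the family studied by A. Waldron \cite{Wd}. We know of no earlier example with the logarithmic rate in (iii).

We follow Brendle's scheme of solving the equation modulo a fibrewise cokernel. The new difficulty is that the error of the natural ansatz does not decay towards a zero in scale-invariant norms. Consequently the linear part $L$ of the spinor has to change with the scale $r=e^{-t}$, by a large relative amount. We show that it obeys an explicit cubic equation $\dot L=N(L)$, up to small errors. This equation preserves invertibility and has two attracting regimes, which give (ii) and (iii).

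In Section 2, we treat the flat models and compute $N$.

In Section 3, we define approximate solutions whose parameters depend on $t$.

In Section 4, we invert the linearized operator modulo the fibrewise cokernel.

In Section 5, we do the same for the nonlinear equation.

In Section 6, we solve the balancing condition and deduce Theorem 1.1.

In Section 7, we show that the hypotheses can be satisfied with arbitrarily many zeros of both signs.

\section{The model problems on $\R^8$}

We write $X=(x,y)\in\HH\oplus\HH$ and denote the unit quaternions by $e_0=1,e_1,e_2,e_3$. The indices $i,j$ run from $0$ to $3$, and $k$ from $1$ to $3$. We fix the H\"older exponent $\gamma=\frac18$.

Let $\Omega_0$ be the structure for which $\Lambda^2_+$ is spanned by the components of $d\bar x\wedge dx-d\bar y\wedge dy$ and $dy\wedge d\bar x$. It is the structure of \cite{Br} with the last coordinate of each factor reversed. For $V\in\HH$, let $V^h$ and $V^v$ be the corresponding vectors in the first and second factor. We identify $P_+F$ with the collection
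\[F'_k=\tfrac12\sum_i\big(F(e_i^h,(e_ie_k)^h)-F(e_i^v,(e_ie_k)^v)\big),\qquad F''(V)=\sum_iF(e_i^h,(Ve_i)^v).\]
The flat Dirac operator is $D_0u=\sum_i\partial_iu\,\bar e_i$. Let $\cF$ be the space of real linear maps $K:\HH\to\HH$ with $D_0(Kx)=0$, with the Hilbert-Schmidt norm. It is the tangent space at $\{y=0\}$ to the Grassmannian of Cayley planes, and
\[\mathfrak r(K)(x,y)=(K^Ty,-Kx)\]
belongs to $\mathfrak{spin}(7)$ for $K\in\cF$.

For $\Phi=(\Phi_1,\Phi_2)\in\HH^2\setminus\{0\}$ let $\pi=1-\Phi\Phi^*/|\Phi|^2$. The bundle $\Phi^\perp$ carries the connection $\pi d$ (see \cite{ADHM}), whose curvature is
\[\mathbb F(\zeta,\eta)=|\Phi|^{-2}\,\pi(\zeta\eta^*-\eta\zeta^*)\pi.\]
For $\zeta\in\HH^2$ and $q\in\im\HH$ we put
\[\alpha_\zeta(V)=\mathbb F(\zeta,(V,0)),\qquad \hat q=\pi\diag(0,q)\pi.\]
Let $\nabla_V$ denote differentiation in the direction $(V,0)$. Directly from the definitions,
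\begin{equation}\label{alg}
\alpha_\zeta(Ve_i)=\alpha_{\zeta\bar e_i}(V),\qquad \nabla_V\hat q=-\alpha_{(0,q\Phi_2)}(V),\qquad |\alpha_\zeta|\leq C\frac{|\zeta||\Phi_2|}{|\Phi|^3}.
\end{equation}
Where $\Phi_1\neq0$, set $\sigma=\Phi_2\Phi_1^{-1}$. In the unit frame $(1+|\sigma|^2)^{-1/2}(-\bar\sigma,1)$ we have
\begin{equation}\label{frame}
\pi d=d+\frac{\im(\sigma\,d\bar\sigma)}{1+|\sigma|^2},\qquad \hat q=\frac{q}{1+|\sigma|^2},\qquad \alpha_{(0,\eta)}(V)=-\frac{2|\Phi_1|^2}{|\Phi|^4}\im(\eta\,\overline{\sigma V}).
\end{equation}

On each slice $\Phi_2=\text{const}\neq0$ this connection is the basic instanton of scale $|\Phi_2|$. On such a slice, define $(Tg)(V)=\sum_i\nabla_{Ve_i}g_i$ for quadruples $g$ of sections of the adjoint bundle. Anti-self-duality gives $T^*T=\nabla^*\nabla$, and $T^*\alpha=0$ is the linearized anti-self-duality equation together with $d^*\alpha=0$. The form $\alpha_\zeta$ is the derivative of a family of instantons, so by the first identity in (\ref{alg}) it lies in $\ker T^*$. We use the classical fact that the $L^2$-kernel of $T^*$, the tangent space of the framed moduli space, has dimension $8$ (\cite{AHS}, see also \cite[Section 3]{Wa}). Thus $\zeta\mapsto\alpha_\zeta$ is an isomorphism from $\HH^2$ onto this kernel.

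The first result is a variant of \cite[Corollary 2.5]{Br}.

\begin{proposition}
Let $I$ be the connection on $\R^8$ induced by $\Phi=(y,1)$, and let $\rho=1+|y|$. Let $f\in C^{0,\gamma}(\R^8)$ be an adjoint-valued section of $\Lambda^2_+$, supported in $\{|y|\leq R\}$, such that $f''(x,\cdot)$ is $L^2$-orthogonal to all $\alpha_\zeta$ for every $x$. Then there is a solution of $P_+d_Ia=f$, linear in $f$, with
\[\rho^3|a|+\rho^4|\nabla a|+\rho^{4+\gamma}[\nabla a]_{\gamma,B_{\rho/4}}\leq C_R\|f\|_{C^{0,\gamma}}.\]
\end{proposition}

\textbf{Proof.}
Since $I$ is pulled back from the second factor, the Weitzenb\"ock formula (\cite[Proposition 2.3]{Br}) takes the form
\[4(d_Id_I^*\phi)'=\nabla^*\nabla\phi',\qquad 4(d_Id_I^*\phi)''=(-\Delta_x+TT^*)\phi''.\]
For each $x$, solve $T^*Tg=T^*f''$ on $\R^4$ with $\nabla g\in L^2$ and $g\in L^4$. Then $f''-Tg$ lies in the $L^2$-kernel of $T^*$ and is orthogonal to it, so $Tg=f''$. For $|y|>R$ the function $|g|$ is subharmonic, whence $g=O(\rho^{-2})$. There $Tg=0$, and the connection form (\ref{frame}) is $O(\rho^{-3})$. Hence the flat version of $T$, applied to $g$, is $O(\rho^{-5})$. Its fundamental solution is homogeneous of degree $-3$, so $g=O(\rho^{-3})$.

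Let $\mathcal G$ be the Green operator of $\nabla^*\nabla$ on $\R^8$. By Kato's inequality its kernel is dominated by the Euclidean one. Therefore $\mathcal Gf'=O(\rho^{-2})$ and $\mathcal Gg=O(\rho^{-1})$, and the interior gradient estimate gives $T\mathcal Gg=O(\rho^{-2})$. Define $\phi$ by $\phi'=\mathcal Gf'$ and $\phi''=T\mathcal Gg$. Then $a=4d_I^*\phi$ solves the equation, and Schauder estimates on balls of radius comparable to $\rho$ give the bound. \qed

\medskip
Let $\avg$ denote the average over unit quaternions $\theta$. For an $\HH$-valued function $f$ of $x$, define $\Pi f(t)\in\cF$ by
\[\langle\Pi f(t),K\rangle=4\avg\langle f(e^{-t}\theta)\,\theta,K\theta\rangle\qquad\text{for all }K\in\cF.\]

\begin{lemma}
Let $w(r)$ be positive and nondecreasing, with $r^{-1/2}w(r)$ nonincreasing. If $u$ is continuous, supported in the unit ball of $\HH$, and $|D_0u|\leq w(|x|)$, then
\[\Big|u(x)-u(0)+\Big(\int_0^{-\log|x|}\Pi D_0u\,dt\Big)x\Big|\leq C|x|\,w(|x|).\]
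Moreover, $\Pi D_0u=0$ for every $u$ which is smooth on $\HH\setminus\{0\}$ and homogeneous of degree one.
\end{lemma}

\textbf{Proof.}
With $f=D_0u$ we have
\[u(x)-u(0)=\frac1{2\pi^2}\int f(x')\Big(\frac{x-x'}{|x-x'|^4}+\frac{x'}{|x'|^4}\Big)dx'.\]
The region $|x'|\leq2|x|$ contributes $O(|x|w)$. Elsewhere the bracket equals $|x'|^{-4}(x-4\langle x,\theta\rangle\theta)+O(|x|^2|x'|^{-5})$, where $\theta=x'/|x'|$, and the remainder again contributes $O(|x|w)$. The linear map $x\mapsto f(x')(x-4\langle x,\theta\rangle\theta)$ lies in $\cF$, and its inner product with $K\in\cF$ is $-4\langle f(x')\theta,K\theta\rangle$. This gives the estimate. For the last statement, note that $\Pi D_0u$ is constant, and apply the estimate to a cut-off of $u$ with constant $w$. \qed

\medskip
Now let $L\in\cF$, and let $A_L$ be the connection induced by $\Phi_L=(y,Lx)$. Its curvature satisfies
\begin{equation}\label{FL}
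F''=0,\qquad F'_k=|\Phi_L|^{-2}\hat q_k,\qquad q_k=q_k(L)=\im\sum_iLe_i\,\overline{L(e_ie_k)}.
\end{equation}
We remove this error by an explicit correction. Let $\tau=|\Phi_1|^2/|\Phi_2|^2$, and define $H(\tau)$ by
\[H(0)=0,\qquad \frac{dH}{d\tau}=\frac{(1+\tau)^2}{4\tau^4}\int_0^\tau\frac{s^3\,ds}{(1+s)^3}.\]
As functions of $\Phi\in\HH^2\setminus\{0\}$ and $L$, we set
\[\mathbf b(V)=-\sum_k\nabla_{Ve_k}(H\hat q_k),\qquad \mathbf e(V)=\sum_i\nabla_{(0,Le_i)}\mathbf b(Ve_i).\]
We regard $\mathbf b$ as a $1$-form in $y$, and $\mathbf e$ as an element of $\Lambda^2_+$ with $\mathbf e'=0$.

\begin{proposition}
(i) As a function of $\Phi$, $\mathbf b$ is homogeneous of degree $-1$ and of class $C^{1,1/2}$ on $\HH^2\setminus\{0\}$. On each slice, its exterior covariant derivative satisfies $(d\mathbf b)'_k=-|\Phi|^{-2}\hat q_k$. Hence $P_+(F_{A_L}+d_{A_L}\mathbf b(\Phi_L,L))=\mathbf e(\Phi_L,L)$.

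(ii) Let $L$ be invertible and $x\neq0$. Then $\int\langle\mathbf e(\Phi_L,L)-\alpha_{(0,n_L(x))},\alpha_\zeta\rangle\,dy=0$ for all $\zeta$, where
\[n_L(x)=-(Qx)\,\overline{\grad\log|Lx|}+c_L,\qquad Qx=\tfrac12\sum_kq_k\,(Lx)\,\bar e_k,\]
and $c_L\in\HH$ is independent of $x$.
\end{proposition}

\textbf{Proof.}
(i) The function $H$ is smooth on $[0,\infty)$, and for large $\tau$
\begin{equation}\label{H}
H=\tfrac14\log\tau+H_1(1/\tau)+\tau^{-1}H_2(1/\tau)\log\tau
\end{equation}
with $H_1,H_2$ analytic at $0$. By (\ref{alg}), $\nabla_V\hat q$ vanishes to second order on $\{\Phi_2=0\}$. Near this set, therefore, $\mathbf b=\mathbf b_1+\mathbf b_2\log|\Phi_2|$ with $\mathbf b_1,\mathbf b_2$ smooth and $\mathbf b_2=O(|\Phi_2|^2)$. This gives the regularity.

Let $\Delta=\sum_i\nabla_{e_i}\nabla_{e_i}$. Anti-self-duality gives $(d\mathbf b)'_k=-\Delta(H\hat q_k)$. By (\ref{alg}) we have $\Delta\hat q=0$, and then (\ref{frame}) yields
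\[\Delta(H\hat q)=\frac{4(1+\tau)^2}{|\Phi_2|^2\tau^3}\,\frac{d}{d\tau}\Big(\frac{\tau^4}{(1+\tau)^2}\frac{dH}{d\tau}\Big)\hat q=\frac{\hat q}{|\Phi|^2}.\]

(ii) The symmetry $y\mapsto-y$ shows that the integral vanishes for $\zeta=(\zeta_1,0)$. So let $\zeta=(0,\zeta_2)$. Commuting derivatives,
\[\mathbf e(V)=-\sum_{i,k}\nabla_{Ve_ie_k}\nabla_{(0,Le_i)}(H\hat q_k)-\sum_{i,k}\big[\alpha_{(0,Le_i)}(Ve_ie_k),H\hat q_k\big].\]
By (\ref{frame}) and (\ref{H}), as $|y|\to\infty$,
\[\nabla_{(0,Le_i)}(H\hat q_k)=-\tfrac12\,\partial_i\log|Lx|\;\hat q_k+O(|y|^{-2}\log|y|).\]
The remainder contributes nothing after integration by parts, because all $\alpha_\zeta$ are coclosed and $O(|y|^{-3})$. By (\ref{alg}), the main term contributes exactly $\alpha_{(0,\eta)}$ to $\mathbf e$, with $\eta=-(Qx)\,\overline{\grad\log|Lx|}$.

Finally, by (\ref{frame}), both $\sum_j[\alpha_{(0,\eta)}(e_j),\alpha_{(0,\eta')}(e_j)]$ and $\langle\alpha_{(0,\eta)},\alpha_{(0,\eta')}\rangle$ are equal to $|y|^2|Lx|^2|\Phi_L|^{-8}$ times quantities depending only on $\eta,\eta'$. After the substitution $y\mapsto|Lx|\,y$, the Gram matrix of these forms and their pairings with the commutator term are seen to be independent of $x$. This accounts for $c_L$. \qed

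\medskip
We define
\[N(L)=\Pi n_L.\]
This is a smooth vector field on the set of invertible $L\in\cF$, homogeneous of degree $3$, and equivariant under changes of quaternionic frames.

The elements of $\cF$ are the maps $Lx=\sum_kc_k\,x\,\bar e_k$ with $c_k\in\HH$, and changes of frames act on $(c_k)$ through $SO(4)\times SO(3)$. By the singular value decomposition we may take $c_k=s_ke_k$ with $s_1\geq s_2\geq s_3\geq0$. Then $L=\diag(l_0,\dots,l_3)$, where
\[l_0=s_1+s_2+s_3,\qquad l_k=2s_k-l_0,\qquad \textstyle\sum_il_i=0.\]
For invertible $L$, let $\vartheta(L)$ be the maximum of $\log(l_i/l_j)$ over all pairs of equal sign. This function is locally Lipschitz. Since $\sum l_i=0$, each set $\{|L|=1,\ \vartheta\leq\vartheta_0\}$ is a compact set of invertible maps. Put $\nu=0$ if $\det L>0$, and $\nu=\frac14$ if $\det L<0$.

\begin{proposition}
On $\{\vartheta\leq\vartheta_0\}$, solutions of $\dot L=N(L)$ satisfy $\dot\vartheta\leq-c|L|^2\vartheta$, and
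\[\big|N(L)+\nu|L|^2L\big|\leq C|L|^3\vartheta.\]
If $\det L>0$, then also $|q_k(L)|\leq C|L|^2\vartheta$. Here $c,C>0$ depend only on $\vartheta_0$.
\end{proposition}

\textbf{Proof.}
In the normal form, $q_1=8s_2s_3e_1$, and cyclically. Hence $Q=2L^3-\frac12|L|^2L$. Its trace-free part $Q^0$ lies in $\cF$, and
\[(Q^0x)\,\overline{\grad\log|Lx|}=(Q^0x)\,\bar x/|x|^2+D_0\big(Q^0x\,\log(|Lx|/|x|)\big).\]
By Lemma 2.2, $\Pi$ maps this function to $Q^0$, and it annihilates constants. The vector $\eta=L^2\theta/|L\theta|^2$ satisfies $\langle\eta,\theta\rangle=1$, so $\theta\bar\eta\theta=2\theta-\eta$. This determines the contribution of the trace of $Q$. Altogether $N(L)$ is diagonal, with entries
\begin{equation}\label{N}
N_i=-2l_i^3+\tfrac12|L|^2l_i+2\tr(L^3)\,l_i^2m_i,\qquad m_i=\avg\frac{\theta_i^2}{|L\theta|^2}.
\end{equation}

Consider two entries of equal sign. As (\ref{N}) is odd in $L$, we may assume $l_i\geq l_j>0$. The other two entries $l_{i'},l_{j'}$ have sum $-(l_i+l_j)$, so
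\[\tr(L^3)=3(l_i+l_j)(l_{i'}l_{j'}-l_il_j)\leq\tfrac34(l_i+l_j)(l_i-l_j)^2.\]
We claim that
\[l_im_i-l_jm_j\geq0,\qquad (l_i-l_j)(l_im_i-l_jm_j)\leq1.\]
The second inequality follows from $\sum l_i^2m_i=1$. For the first, average over circles in the $(\theta_i,\theta_j)$-plane. Each circle gives a positive multiple of
\[\frac1{2\pi}\int_0^{2\pi}\frac{l_i\cos^2\phi-l_j\sin^2\phi}{\tilde l_i^2\cos^2\phi+\tilde l_j^2\sin^2\phi}\,d\phi=\frac1{\tilde l_i+\tilde l_j}\Big(\frac{l_i}{\tilde l_i}-\frac{l_j}{\tilde l_j}\Big),\]
where $\tilde l=\sqrt{l^2+s}$ for some $s\geq0$ depending on the circle. This is nonnegative. Consequently
\[\frac d{dt}\log\frac{l_i}{l_j}=-2(l_i^2-l_j^2)+2\tr(L^3)(l_im_i-l_jm_j)\leq-\tfrac12(l_i^2-l_j^2),\]
which gives the inequality for $\dot\vartheta$.

The distance from $L/|L|$ to $\{\vartheta=0\}$ in the same component is $O(\vartheta)$, so it remains to consider $\vartheta=0$. If $\det L>0$, then $s_2=s_3=0$, and $q_k=0$, $N=0$. If $\det L<0$, then $L=s\diag(3,-1,-1,-1)$, and
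\[l_0^2m_0=\frac2\pi\int_{-1}^1\frac{9\theta_0^2\sqrt{1-\theta_0^2}}{1+8\theta_0^2}\,d\theta_0=\frac9{16}.\]
Thus $N_0=(-54+18+27)s^3=-9s^3$. Since $N_1=N_2=N_3$ and $\tr N=0$, we get $N=-3s^2L=-\frac14|L|^2L$. \qed

\section{The approximate solutions}

We identify a neighborhood of $S$ with a neighborhood of the zero section in $NS$ by the exponential map, and denote the tautological section by $y$. The bundle $E_0$ is identified with the pull-back of $E_0|_S$ by radial parallel transport.

\begin{lemma}
There is a metric connection on $NS$ such that $\nabla y:TM\to NS$ differs by $O(|y|^2)$ from a linear Riemannian submersion with Cayley kernel. In particular,
\[P_+(\nabla y\wedge\nabla y^*)=O(|y|^2).\]
The induced connections on $\Sigma^+$ and $U$ define operators $D$ on $NS$ and $W$ which do not depend on the choice. If $\Omega$ is torsion-free, the Levi-Civita connection has this property.
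\end{lemma}

\textbf{Proof.}
For any metric connection, $(\nabla y)(\nabla y)^T=1+O(|y|^2)$. To first order in $y$, the failure of $\ker\nabla y$ to be Cayley is a real linear map from $N_xS\cong\HH$ to $\Hom_\R(\HH,\HH)/\cF\cong\HH$. Adding $\im\HH$-valued forms $\theta^U$ and $\theta^+$ to the connections on $U$ and $\Sigma^+$ changes this map, up to sign, by
\begin{equation}\label{tors}
y\mapsto\sum_i\theta^U_i\,y\,\bar e_i-y\sum_i\theta_i^+\bar e_i.
\end{equation}
Every real linear map is of this form, and it determines $\theta^U$ and $\sum\theta_i^+\bar e_i$. This proves existence and independence. The submersions with Cayley kernel near $dy$ lie in one $Spin(7)$-orbit \cite{HL}, and $P_+(dy\wedge d\bar y)=0$, which gives the displayed estimate. For the Levi-Civita connection, $\ker\nabla y$ agrees to first order with the parallel translate of $TS$. \qed

\medskip
To lighten the notation we write as if $\psi_0$ had a single zero $p_0$. In general, the local constructions are performed at each zero. After multiplying $\Omega$ by a constant, the tubular neighborhood and the charts below have radius at least $2$. Fix a cut-off function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$, and put $\chi_1(t)=1-\chi(t/2)$.

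For $p\in S$ near $p_0$, choose unit frames of $\Sigma^\pm,U,E_0$ at $p$ depending smoothly on $p$, and extend them by radial parallel transport. Together with normal coordinates on $S$, they give coordinates $X=(x,y)$ centered at $p$, in which
\[\Omega(0)=\Omega_0,\qquad L_p:=\nabla\psi_0(p)\in\cF,\qquad D=D_0+O(|x|)\,\partial+O(|x|).\]
Let $r$ be a smooth nondecreasing function of $|X|$, equal to $|X|$ for $|X|\leq\frac12$ and to $1$ outside the unit ball. Put $t=-\log r$, and
\[(\mu,\omega)=\begin{cases}(\eps,\ e^{-\kappa\eps^2t})&\text{if $p_0$ is positive},\\ ((\eps^{-2}+t)^{-1/2},\ 1)&\text{if $p_0$ is negative},\end{cases}\]
where $\kappa>0$ is fixed in Lemma 3.2. The scale of the bubble will be comparable to $\lambda=\mu r$. We use the weights
\[\rho=\min(\dist(\cdot,S),1)+\lambda,\qquad w=\eps^2r^{1/2}+\mu^3\omega,\qquad w_1=\eps^2r^{1/2}+\mu^{7/2}\omega,\]
and $\delta=\mu^{-1/4}w$. Since $\eps r^{1/4}\leq C\mu$, we have
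\begin{equation}\label{wts}
w\leq C\mu^2\omega,\qquad \lambda^2+\delta^2+\mu(\eps r+\delta)\leq Cw_1.
\end{equation}

We write $f=O_n(w)$ if
\[\sum_{j\leq n}\rho^j|\nabla^jf|+\rho^{n+\gamma}[\nabla^nf]_{\gamma,B_{c\rho}}\leq Cw\]
at every point, where $c$ is small and fixed; the least $C$ is denoted by $\|f\|_{n,w}$. The same notation is used for other weights, and on $S$, where $\rho=\lambda$. We write $O^r_n$ and $\|\cdot\|^r_{n,w}$ if $\rho$ is replaced by $r$. We shall often use the following observation:
\begin{equation}\label{van}
\text{if $f=O_1^r(w)$ and $f$ vanishes along $S$, then $f=O_0(w\rho/r)$.}
\end{equation}

A set of \emph{admissible gluing data} $(z,h,v)$ consists of $z\in\HH^2$, a map $h:[0,\infty)\to\cF^2$ vanishing on $[0,1]$, and a section $v$ of $NS\oplus W$, such that
\[|z|\leq\eps^{7/4},\qquad \|h\|_{C^{1,\gamma}([t,t+1])}\leq(\mu^{-1/4}w_1)(t),\qquad \|v\|^r_{1,r\delta}\leq1.\]
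The center $p$ is determined by $\eps\psi_0(p)+z_2=0$. We identify sections for different $p$ by a smooth family of bundle maps which match the coordinates, and use the norm for $p=p_0$ in the last condition. With the topology of locally uniform convergence, the admissible data then form a compact convex set $\mathcal K$. From now on $\eps$ is small, and all constants are independent of $\eps$ and of the data.

Define $\ell=(\ell_1,\ell_2):[0,\infty)\to\cF^2$ and $L=\eps L_p+\ell_2$ by
\begin{equation}\label{ode}
\ell(0)=0,\qquad \dot\ell=(0,\chi_1N(L))+h.
\end{equation}

\begin{lemma}
For a suitable $\kappa>0$, the solution of (\ref{ode}) exists for all $t$, and
\[|L|\leq C\mu,\quad |L^{-1}|\leq C\mu^{-1},\quad |q_k(L)|\leq C\mu^2\omega,\quad |N(L)|\leq C\mu^3\omega.\]
Moreover $\|\dot\ell\|_{C^{1,\gamma}([t,t+1])}\leq C\delta$.
\end{lemma}

\textbf{Proof.}
Write $\dot L=N(L)+\tilde h$. Then $|\tilde h|\leq2\mu^{-1/4}w_1$, and for either sign of the zero
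\begin{equation}\label{int}
\int_0^\infty\mu^{-5/4}w_1\,dt\leq C_\kappa\,\eps^{1/4}.
\end{equation}
Fix a large $\Lambda$, and consider the maximal interval on which $\vartheta(L)\leq\vartheta(L_{p_0})+1$ and $\Lambda^{-1}\mu\leq|L|\leq\Lambda\mu$. There, by Proposition 2.4,
\[\dot\vartheta\leq-c|L|^2\vartheta+C|\tilde h|/|L|\]
almost everywhere. By (\ref{int}), the integral of the last term is $o(1)$ as $\eps\to0$. Hence $\vartheta\leq\vartheta(L_{p_0})+o(1)$ and $\int|L|^2\vartheta\,dt\leq C$. Using Proposition 2.4 again,
\[\frac d{dt}|L|^{-2}=2\nu+\phi\,|L|^{-2}\qquad\text{with}\quad\int|\phi|\,dt\leq C.\]
So $|L|^{-2}$ is comparable to $\eps^{-2}+\nu t$, and thus to $\mu^{-2}$, with constants independent of $\Lambda$ and $\kappa$. For large $\Lambda$ the interval is therefore $[0,\infty)$. In the positive case, choose $\kappa$ so that $c|L|^2\geq2\kappa\eps^2$. The inequality for $\dot\vartheta$ then gives $\vartheta\leq C\omega$. The remaining bounds follow from Proposition 2.4 and (\ref{ode}). \qed

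\medskip
The section of $NS\oplus W$ represented by the data is
\begin{equation}\label{u}
u=(0,\eps\psi_0)+\chi(|x|)\,z+\ell(t)\,x+v.
\end{equation}
The terms $z_1$ and $\ell_1$ move the singular point off $S$ and rotate the Cayley plane. We realize them by a map $\Theta=\Theta_1\circ\Theta_2$ of $M$, supported in the unit ball. By Lemma 3.1 there is $G\in GL(8,\R)$, depending smoothly on $(p,z_1)$ and equal to $1$ for $z_1=0$, with $G^*\Omega(0,-z_1)=\Omega_0$ and $dy\circ G=dy+O(|z_1|^2)$. Let $g(t)\in Spin(7)$ solve $g^{-1}\dot g=\mathfrak r(h_1)$, $g(0)=1$. Put
\[\Theta_1(X)=X+\chi(|X|)\big((0,-z_1)+GX-X\big),\qquad\Theta_2(X)=g(t)X.\]
By (\ref{int}), $g(t)$ converges as $t\to\infty$, and $d\Theta=1+O^r_1(\eps^{5/4})$. We shall solve the instanton equation for $\tilde\Omega=\Theta^*\Omega$. Let $\tilde B=\Theta^*B$, so that $\tilde B-B=O^r_1(\eps)$. Let $\sP=P_+\tilde P_+$, where $\tilde P_+$ is the projection defined by $\tilde\Omega$. The maps $\sP$ and $\tilde P_+$ have the same kernel.

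With $\beta=\chi(4|y|/r)$, we define a section of $\Hom_\HH(\Sigma^+,U\oplus E_0)$ on the tubular neighborhood by
\[\Phi=(y,\psi)+\beta v,\qquad\psi=\chi(|y|)\big(\eps\psi_0+\chi(|x|)z_2\big)+\ell_2(t)\,x.\]
In the chart, $\psi=L(t)x+O^r_2(\eps r^2)$. On the support of $\beta$ we have $|\psi|\geq c\lambda$. For $t\leq\eps^{-1/2}$ this follows from transversality and $\ell_2=o(\eps)$, and for larger $t$ from Lemma 3.2. Hence
\begin{equation}\label{pi}
|\Phi|\geq c\rho,\qquad\Phi=O_1(\rho),\qquad\Phi_2=O_1(\lambda),\qquad\pi|_U=O_1(\lambda/\rho).
\end{equation}
Let $E=\Phi^\perp\subset U\oplus E_0$, and let $A$ be the projected connection, where $E_0$ carries $\tilde B$. For $|y|\geq1$ we have $(E,A)=(E_0,\tilde B)$, so both extend to $M\setminus\{p\}$. We also put
\[b=\chi(|X|)\,\mathbf b(\Phi,L(t))=O_1(\mu^2\omega/\rho).\]
The approximate solution is $A+b$.

It remains to describe the fibrewise cokernel. Writing $y$ for $(y,0)$, let $J(\eta)=\eta\wedge\nabla y^*+\nabla y\wedge\eta^*$. For a section $\xi$ of $\Hom_\HH(\Sigma^-,U\oplus E_0)$ over $S$, let $\xi\,dx$ be the $1$-form $V\mapsto\xi\circ V$, pulled back from $S$, and put
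\[\iota(\xi)=\beta\,|\Phi|^{-2}\,\pi\,P_+J(\tfrac14\xi\,dx)\,\pi.\]
In the flat model, $\iota(\xi)'=0$ and $\iota(\xi)''=\beta\alpha_\xi$. For any section $u$ we have
\begin{equation}\label{J}
P_+J(\nabla u)=P_+J(\tfrac14Du\,dx)\qquad\text{along }S.
\end{equation}

\begin{proposition}
The error $e=\sP F_{A+b}-\iota(Du)$ satisfies
\[e=\chi(|X|)\,\mathbf e(\Phi,L(t))+O_0(w_1\rho^{-2})=O_0(w\rho^{-2}).\]
Moreover $\tilde\Omega-\Omega=O^r_1(\delta)$.
\end{proposition}

\textbf{Proof.}
We begin with $\tilde\Omega$. Let $Y$ be the vector field obtained by linearizing $\Theta$ in $(z_1,\ell_1)$. The form $\Theta_1^*\Omega$ is smooth in $(X,z_1)$ and equals $\Omega_0$ at $X=0$. Since $g\in Spin(7)$,
\[\Theta_2^*\Omega_0=(1+\mathfrak r(h_1)X\otimes dt)^*\Omega_0.\]
For the remaining part $\Theta_1^*\Omega-\Omega_0=O(r)$ we use $g=1+\mathfrak r(\ell_1)+O(\eps^{7/2}t^2)$ and $|\ell_1|\leq C\eps^{7/4}t$. Taylor expansion gives
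\[\tilde\Omega=\Omega+\mathcal L_Y\Omega+O^r_1(w_1),\qquad\mathcal L_Y\Omega=O^r_1(\delta).\]
Let $\dot P_+$ be the variation of $P_+$ in the direction $\mathcal L_Y\Omega$. The $y$-component of $Y$ is $-u_1$, where $u_1=\chi(|X|)z_1+\ell_1(t)x$. Its $y$-derivative vanishes on $S$, so $\mathcal L_Y\nabla y=-\nabla u_1$ along $S$. By Lemma 3.1, the Lie derivative of $P_+(\nabla y\wedge\nabla y^*)$ vanishes along $S$. Thus $\dot P_+(\nabla y\wedge\nabla y^*)=P_+J(\nabla u_1)$ there. With (\ref{van}) and (\ref{J}) we obtain
\begin{equation}\label{T1}
\sP(\nabla y\wedge\nabla y^*)=\beta P_+J(\tfrac14Du_1\,dx)+O_0(\rho^2+\delta\rho/r+w_1).
\end{equation}

Now write $\nabla\Phi=\nabla y+\eta$. Then $\eta=O_0(\mu)$, and in the chart $\eta=(0,L\,dx)+O_0(\eps r+\delta)$. The Gauss equation reads
\begin{equation}\label{gauss}
F_A=\pi F_{U\oplus E_0}\pi+|\Phi|^{-2}\pi\big(\nabla y\wedge\nabla y^*+J(\eta)+\eta\wedge\eta^*\big)\pi.
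\end{equation}
By (\ref{pi}), each factor with values in $U$ gains $\lambda/\rho$ from the adjacent $\pi$. As $\sP F_{\tilde B}=0$, the first term contributes $O_0(\lambda^2\rho^{-2})$ to $\sP F_A$. The remainder in (\ref{T1}) contributes $O_0((\lambda^2+\mu\delta+w_1)\rho^{-2})$.

Consider $J(\eta)$. Replacing $\sP$ by $P_+$ and $\tilde B$ by $B$ costs $O_0(\mu\delta+\eps\lambda)$. Because $L(t)\in\cF$, we have $P_+J(\nabla\psi)=O^r_1(\eps r+\delta)$. Also, the normal derivative of $\psi$ vanishes on $S$. So (\ref{van}) and (\ref{J}) apply to this term. For $v$ we use (\ref{J}) directly, together with $v\,d\beta=O_0(\delta\rho/r)$. This gives
\[\sP J(\eta)=\beta P_+J(\tfrac14D(u-u_1)\,dx)+O_0\big((\eps r+\delta)\rho/r+w_1\big).\]
After multiplication by $\lambda/\rho$ the remainder is $O_0(w_1)$, by (\ref{wts}). Hence
\[\sP F_A=\iota(Du)+|\Phi|^{-2}\pi\,\sP(\eta\wedge\eta^*)\,\pi+O_0(w_1\rho^{-2}).\]

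Where $r\geq\frac14$, the middle term and all terms involving $b$ are $O_0(\eps^2\rho^{-2})$, which suffices. Where $r\leq\frac12$, the middle term has components $F'_k=|\Phi|^{-2}\hat q_k(L)$ and $F''=0$, up to $O_0(\mu(\eps r+\delta)\rho^{-2})$; compare (\ref{FL}). By the chain rule, $d_Ab$ is obtained by differentiating $\mathbf b$ at the point $\Phi$ in the direction $(dy,L\,dx)$, up to an error of the same size. Proposition 2.3(i) shows that the components $F_k'$ cancel and that $\mathbf e(\Phi,L)$ remains. Finally $b\wedge b=O_0(\mu^4\omega\rho^{-2})$, and $\mathbf e(\Phi,L)=O_0(\mu^3\omega\rho^{-2})$ by Lemma 3.2. \qed

\section{The linearized operator in weighted H\"older spaces}

\begin{proposition}
There is a linear map $f\mapsto(a,\xi)$, defined on adjoint-valued sections of $\Lambda^2_+$ over $M\setminus\{p\}$, such that
\[\sP d_Aa=f+\iota(\xi),\qquad\|a\|_{1,w/\rho}+\|\xi\|_{0,w}\leq C\|f\|_{0,w/\rho^2}.\]
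\end{proposition}

\textbf{Proof.}
Let $\|f\|_{0,w/\rho^2}=1$. By a Neumann series, it is enough to solve the equation up to an error of norm at most $\frac12$.

\emph{Step 1: away from the bubbles.} By hypothesis, $d_B^*(P_+d_Bd_B^*)^{-1}$ is a right inverse of $P_+d_B$. It is a pseudodifferential operator of order $-1$ with coclosed values. Conjugating by the bi-Lipschitz map $\Theta$, we obtain a right inverse $G_M$ of $\sP d_{\tilde B}$ whose kernel is $O(\dist^{-7})$. On a ball $B_s(X)$ with $s\geq c\rho(X)$ we have
\[w\leq Cw(X)\,(s/\rho(X))^{1/2},\qquad\int_{B_s(X)}\rho^{-2}\leq Cs^6.\]
Summing over dyadic $s$, and treating $B_{c\rho}(X)$ separately, we find
\[\int_M\dist(X,X')^{-7}\,(w\rho^{-2})(X')\,dX'\leq C\,w(X)/\rho(X).\]
Together with interior Schauder estimates, this shows that $G_M$ maps $O_0(w\rho^{-2})$ to $O_1(w/\rho)$.

On $\{|y|\geq\lambda/2\}$, the frame (\ref{frame}) identifies $E$ with $E_0$, and $A-\tilde B=O_0(\lambda^2\rho^{-3})$. Let $\chi_0=1-\chi(|y|/\lambda)$ and $a_0=\chi_0G_M(\chi_0f)$. Then $a_0=O_1(w/\rho)$ and
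\[f_0:=f-\sP d_Aa_0=O_0(w\lambda^2\rho^{-4}).\]

\emph{Step 2: near the bubbles.} Let $1\ll R\ll R'$ be constants, and put $\chi_R=\chi(|y|/R\lambda)$. Since $|d\lambda|\leq C\eps$, we can cover $S\setminus\{p\}$ by balls of radius $R'\lambda(x_n)$ about points $x_n$, $n\geq1$, such that the balls of eight times the radius have bounded overlap. Let $(\phi_n)$ be a subordinate partition of unity with the natural derivative bounds.

Dilate the ball of radius $8R'\lambda(x_n)$ about $x_n$ in $M$ by $\lambda(x_n)^{-1}$, and identify $E$ with $(y,\psi(x_n))^\perp$ by normalized orthogonal projection. As $\eps\to0$, uniformly in $n$ and in the data, $w/w(x_n)\to1$, $\tilde\Omega\to\Omega_0$ in $C^{0,\gamma}$, and $\lambda(x_n)^{-1}(\Phi-(y,\psi(x_n)))\to0$ in $C^{1,\gamma}$. Up to a bounded dilation and a change of frame, the model is that of Proposition 2.1.

Transfer $f_n=\phi_n\chi_Rf_0$ to the model. Define $\xi_n(x)$ by requiring $f_n''+\chi_R\alpha_{\xi_n}$ to be orthogonal to all $\alpha_\zeta$ on the fibre over $x$. The decay of $f_0$ gives $\|\xi_n\|_{0,w}\leq C$, with $C$ independent of $R$ and $R'$. Let $a_n$ be the solution given by Proposition 2.1 for the right-hand side $f_n+\chi_R\iota(\xi_n)$. Cut it off between the radii $4R'$ and $8R'$, and transfer it back to $M$. Put $a=a_0+\sum a_n$ and $\xi=\sum\xi_n$.

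The error $\sP d_Aa-f-\iota(\xi)$ has three parts. The first is $-(1-\chi_R)(f_0+\iota(\xi))$. Its norm is at most $CR^{\gamma-1}$, because $\iota(\xi)=O_0(w\rho^{-2}(\lambda/\rho)^{1-\gamma})$. The second comes from cutting off the $a_n$, and has norm at most $C_R/R'$. The third comes from the comparison with the model, and tends to zero with $\eps$. We choose first $R$, then $R'$, and then $\eps$. \qed

\section{The nonlinear equation}

\begin{proposition}
For all admissible data there exist $a=O_1(w/\rho)$ and $\xi=O_0(w)$ such that $\tilde A=A+b+a$ satisfies
\[\sP F_{\tilde A}=\iota(Du+\xi).\]
For fixed $\eps$, the section $\xi$ depends continuously on the data in the topology of locally uniform convergence.
\end{proposition}

\textbf{Proof.}
The equation is equivalent to
\begin{equation}\label{nl}
e+\sP\big(d_Aa+[b\wedge a]+a\wedge a\big)=\iota(\xi).
\end{equation}
Let $(a,\xi)$ be the image of $f$ under Proposition 4.1. Then (\ref{nl}) becomes
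\[f=-e-\sP([b\wedge a]+a\wedge a).\]
By Proposition 3.3, $\|e\|_{0,w/\rho^2}\leq C_0$. Since $w\leq C\eps^2$ and $b=O_1(\eps^2/\rho)$, the right-hand side has Lipschitz constant $O(\eps^2)$ on the ball of radius $2C_0$. It therefore has a unique fixed point there.

If a sequence converges in $\mathcal K$, then by interpolation $\Phi$, $b$ and $d\Theta$ converge in $C^{1,\gamma/2}_{loc}$ away from $p$. The cut-off functions in Section 4 can be chosen to depend continuously on $p$ and on nothing else in the data. The sums there are locally finite, and the integrals are uniformly dominated. Hence every term of the Neumann series, and every iterate of the contraction, converges locally uniformly along the sequence. The series and the iteration converge in norm uniformly on $\mathcal K$, so the same holds for $\xi$. \qed

\section{Solving the balancing condition}

It remains to find admissible data with
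\begin{equation}\label{bal}
Du+\xi=0.
\end{equation}
The bound $\xi=O(w)$ alone would allow $L$ to degenerate. The next result identifies the part of $\xi$ which acts on $L$. We apply $\Pi$ to each of the two components.

\begin{proposition}
Let $\varphi$ be a smooth function supported in $[-1,1]$. For $t\geq2$,
\[\Big|\int\varphi(t-t')\,\big(\Pi\xi(t')-(0,N(L(t)))\big)\,dt'\Big|\leq C_\varphi\,w_1(t).\]
\end{proposition}

\textbf{Proof.}
Fix $t$, and evaluate $r,\mu,\lambda,w,w_1$ and $L$ at $t$. Both $\xi$ and $N(L)$ are $O(w)$. So we may assume $\eps^2r^{1/2}\leq\mu^3\omega$, for otherwise $w\leq2w_1$. Then $r\leq\mu^2$, $\delta\leq C\mu^2$ and $\mu^{1/2}w\leq2w_1$.

Consider the region where $|\log(|x|/r)|\leq1$ and $|y|\leq|x|/8$. There $\beta=1$, $\Phi-\Phi_L=O_1(\mu\rho)$, $\tilde\Omega-\Omega_0=O(\mu)$, and the connection form of $U\oplus E_0$ is $O(\mu/\rho)$. Identify $E$ with $\Phi_L^\perp$ by normalized projection. Since $\mathbf e$ is $C^{0,1/2}$ in $\Phi$, replacing its arguments by $(\Phi_L,L)$ costs $O((\mu^{7/2}\omega+\mu^2\delta)\rho^{-2})$. Thus (\ref{nl}) and Proposition 3.3 give
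\begin{equation}\label{frozen}
\big|(d_{A_L}a)''+\mathbf e(\Phi_L,L)-\alpha_\xi\big|\leq Cw_1\rho^{-2}.
\end{equation}

Let $\zeta(x)\in\HH^2$ be supported in this annulus, with $|\zeta|+r|\nabla\zeta|\leq C$. We pair (\ref{frozen}) with $Z=\chi(8|y|/|x|)\,\alpha_\zeta$ and integrate. We have $|Z|\leq C\lambda\rho^{-3}$, so the right-hand side gives $O(w_1)$ on each fibre. In
\[(d_{A_L}a)''(V)=\sum_i\big(\nabla_{e_i^h}\,a((Ve_i)^v)-\nabla_{(Ve_i)^v}\,a(e_i^h)\big)\]
we integrate by parts. The first term puts an $x$-derivative on $Z$. In the second only the derivative of the cut-off survives, because the forms $\alpha_{\zeta e_i}$ are coclosed. Both resulting integrands are $O(w\rho^{-1}\cdot\mu\rho^{-3})$, with fibre integral $O(\mu w|\log\mu|)=O(w_1)$. Removing the cut-off from the other two terms costs $O(\mu w)$ on each fibre. By Proposition 2.3(ii),
\[\Big|\iint\langle\alpha_{\xi-(0,n_L)},\alpha_\zeta\rangle\,dy\,dx\Big|\leq Cr^4w_1.\]
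The Gram matrix of the forms $\alpha_\zeta$ is positive definite, and it is smooth and homogeneous of degree zero in $Lx$. It can therefore be absorbed into $\zeta$, and we obtain $|\int\langle\xi-(0,n_L),\zeta\rangle\,dx|\leq Cr^4w_1$. Now take $\zeta=\varphi(t+\log|x|)\,r^4|x|^{-6}(Kx)\,\bar x$ with $K\in\cF^2$. \qed

\begin{proposition}
There are admissible data satisfying (\ref{bal}), with $|z|\leq C\eps^2$.
\end{proposition}

\textbf{Proof.}
We construct a continuous map $(z,h,v)\mapsto(z^*,h^*,v^*)$ from $\mathcal K$ to itself. Let $\bar w=\mu^{-\gamma}w$. This weight satisfies the hypotheses of Lemma 2.2, and passing from the scale $\lambda$ to the scale $r$ gives $\xi=O^r_0(\bar w)$.

Since $D$ is surjective, we may put
\[u^*=-D^*(DD^*)^{-1}\xi,\qquad z^*=u^*(p).\]
As $|\xi|\leq C\eps^2$, the $W^{1,8}$-estimate gives $\|u^*\|_{C^{0,1/2}}\leq C\eps^2$. In particular $|z^*|\leq C\eps^2$. Schauder estimates for $u^*-z^*$ on annuli give $|\nabla u^*|\leq C\eps^{2-\gamma}r^{-1/2}$. Hence, on the unit ball,
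\[D_0(\chi(|x|)u^*)=-\xi+O(\eps^{2-\gamma}r^{1/2}).\]
By Lemma 2.2 there is a path $\ell^\circ$ in $\cF^2$ with $\ell^\circ(0)=0$ and
\[u^*=z^*+\ell^\circ(t)x+O(r\bar w),\qquad\dot\ell^\circ=\Pi\xi+O(\eps^{2-\gamma}r^{1/2}).\]
Fix $\varphi$ as in Proposition 6.1 with $\int\varphi=1$, and define
\[\ell^*=\chi_1\cdot(\varphi*\ell^\circ),\qquad h^*=\dot\ell^*-(0,\chi_1N(L)),\qquad v^*=u^*-\chi(|x|)z^*-\ell^*(t)x.\]

We apply Proposition 6.1 to $\varphi$ and to its first two derivatives, which have integral zero. The first two derivatives of $N(L(t))$ are $O(\mu^2\delta)$. It follows that
\[\|h^*\|_{C^2([t,t+1])}\leq C\mu^{-\gamma}w_1\]
for $t\geq2$. For $t\leq2$ this bound is immediate, and $h^*=0$ on $[0,1]$.

Next, $|\ell^*-\ell^\circ|\leq C\bar w$, so $|v^*|\leq Cr\bar w$. We have $D(\chi z^*)=O^r_0(\eps^2r)$. Since $|\ell^*|\leq C\eps^{2-\gamma}t$, we also have $D(\ell^*x)=O^r_0(\bar w)$. Thus $Dv^*=O^r_0(\bar w)$, and Schauder estimates give $v^*=O^r_1(r\bar w)$.

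For small $\eps$ we have $C\mu^{-1/8}\leq\mu^{-1/4}$, so $(z^*,h^*,v^*)\in\mathcal K$. The map is continuous by Proposition 5.1 and dominated convergence. By the Schauder-Tychonoff theorem it has a fixed point. There $h^*=h$ and (\ref{ode}) imply $\ell^*=\ell$. By (\ref{u}) we get $u=(0,\eps\psi_0)+u^*$, and hence $Du=-\xi$. \qed

\medskip
\textbf{Proof of Theorem 1.1.}
Take the data from Proposition 6.2, and put $A_\eps=\Theta_*\tilde A$ and $p^\eps=\Theta(p)$. Then $P_+F_{A_\eps}=0$, and $\dist(p^\eps,p_0)\leq C\eps$. The connection and its curvature are locally $C^{0,\gamma}$. On small balls, the implicit function theorem provides a Coulomb gauge of class $C^{1,\gamma}$, and in this gauge $A_\eps$ is smooth by elliptic regularity. For the same reason it suffices to check the convergence statements in $C^0$, with locally bounded curvature.

By (\ref{pi}), (\ref{gauss}) and the bounds on $a$ and $b$,
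\begin{equation}\label{curv}
F_{\tilde A}=|\Phi|^{-2}\,\pi(\nabla y\wedge\nabla y^*)\pi+O(1+\mu\lambda\rho^{-3}).
\end{equation}
The first term is the curvature of the basic instanton of scale $|\Phi_2|$, evaluated at $\Phi_1$. It is $O(\lambda^2\rho^{-4})$, and it is comparable to $\lambda^{-2}$ on $S$. The square of $\mu\lambda\rho^{-3}$ has fibre integral $O(\mu^2)$. Hence the energy is finite, and $r^2\max_{\partial B_r}|F_{A_\eps}|$ is comparable to $\mu^{-2}$. These are the curvature bounds in (ii) and (iii).

As $\eps\to0$, $\Theta$ tends to the identity and moves points by $o(\eps)$. Away from $p_0$ we have $u=(0,\eps\psi_0)+o(\eps)$ in $C^1$, and everywhere $\rho(|a|+|b|)\leq C\eps^2$. Together with (\ref{curv}), this gives (i).

Now fix $\eps$ and let $t\to\infty$. Then $w$, $\delta/\mu$ and $\mu^2\omega$ tend to zero, so $a$, $b$ and $v$ disappear in the blow-up. The blow-ups of $\Theta$ converge to the isomorphism $G\,g(\infty)$ from $(\R^8,\Omega_0)$ to $(T_{p^\eps}M,\Omega)$.

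If $p_0$ is positive, $\dot L$ is integrable and $\vartheta(L)\to0$. Thus $L$ converges to a map $L_\infty$ which in suitable frames is $x\mapsto s\,e_1x\bar e_1$, with $s>0$. The blow-up limit $A_{L_\infty}$ is the pull-back of the instanton of scale $s$ under the Hopf map $(x,y)\mapsto[y:e_1x\bar e_1]$.

If $p_0$ is negative, then $\lambda/r=\mu\to0$. By (\ref{frame}) the blow-ups converge to the trivial connection on $\{y\neq0\}$, and by (\ref{curv}) the energy concentrates on $\{y=0\}$ with density $8\pi^2$. \qed

\section{Discussion}

We finish by checking that both kinds of zeros occur in the setting of \cite{Br}. D. Joyce \cite[Example 14.3.3]{Jo} constructed a closed manifold $M$ with holonomy $Spin(7)$ containing a Cayley $K3$ surface $S$ with self-intersection zero; see also \cite[Example 1.5]{Wa}. Let $B$ be the trivial connection. Then $W$ has Euler number zero, and $D$ has real index $4$ on each of $NS$ and $W$.

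\begin{proposition}
For every $n$, this manifold has an almost $Spin(7)$-structure for which $S$ is Cayley and the hypotheses of Theorem 1.1 hold, with a spinor having $n$ positive and $n$ negative zeros.
\end{proposition}

\textbf{Proof.}
Rotate $\Omega$ by a field of orthogonal maps which is the identity along $S$ and tilts $TS$ to first order in $y$. In this way the linear map in the proof of Lemma 3.1 can be changed arbitrarily. By (\ref{tors}), we may thus change the connection on $U$ at will, and independently add any term $\psi\mapsto\psi\theta$ to $D$ on $W$, where $\theta$ is a section of $\Hom_\HH(\Sigma^-,\Sigma^+)$.

Near $2n$ points choose local solutions of $D\psi_0=0$ with transverse zeros of the required signs. Since the Euler number vanishes, they extend to a section $\psi_0$ without further zeros. Adding the term $\theta=-\psi_0^{-1}D\psi_0$ makes $\psi_0$ harmonic.

We now remove the three cokernels in turn. The cokernel of a Fredholm operator becomes smaller under a small perturbation whose derivative pairs some element of the kernel nontrivially with some element $\phi$ of the cokernel. In each case below, $\phi\neq0$ on a dense set by unique continuation.

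If $D$ is not surjective on $W$, its kernel has dimension greater than $4$. It therefore contains $f\psi_0$, where $f$ is a nonconstant $\HH$-valued function away from the zeros. Vary $\psi_0$ by $\dot\psi$, supported away from the zeros, and adjust $\theta$ accordingly. The pairing is
\[-\int\langle fD\dot\psi,\phi\rangle=\int\Big\langle\dot\psi,\sum_i\partial_i\bar f\,\phi\,e_i\Big\rangle.\]
The cokernel is invariant under left multiplication by $\HH$, and the map $\phi\mapsto\sum\partial_i\bar f\,\phi\,e_i$ is nonzero where $df\neq0$. So the pairing can be made nonzero.

If $D$ is not surjective on $NS$, take $v\neq0$ in its kernel. The pairing $\int\sum\langle\theta^U_iv\bar e_i,\phi\rangle$ is nonzero for some $\theta^U$, and this perturbation does not affect $W$.

Finally, the complex $\Omega^0\to\Omega^1\to\Omega^2_+$ has Euler characteristic $1$, as for the torsion-free structure, and $b_1(M)=0$. If $0\neq\phi\in H^2_+(M)$, there is therefore a form $a$ with $P_+da=0$ and $da\neq0$. Vary $\Omega$ by an endomorphism field $Z$ supported away from $S$. Up to sign, the pairing is $\int\langle Z\cdot da,\phi\rangle$. It is nonzero for some $Z$, because nonzero elements of $\Lambda^2_+$ are invertible matrices. \qed

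\medskip
Theorem 1.1 holds in particular for torsion-free $\Omega$, but we have not verified its hypotheses in a torsion-free example with zeros. We also make no claim about uniqueness of $A_\eps$, or about bubbles of higher charge.

\end{document}
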